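# On higher order embeddings of general abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** For each $k\ge 2$, we show that a general polarized abelian variety of dimension $g$ and type $(1,\ldots,1,d)$ is $k$-very ample once $d$ exceeds a linear function of $g$, and is $k$-jet ample once $d$ exceeds a polynomial of degree $k$ in $g$. Both orders of growth are optimal. The bounds known before are exponential in $g$.

## 1. Introduction

A line bundle $L$ on a smooth complex projective variety $A$ is *$k$-very ample* if the restriction $H^0(A,L)\to H^0(Z,L|_Z)$ is surjective for every subscheme $Z$ of length $k+1$. It is *$k$-jet ample* if this holds for every $Z$ defined by a product $\mathfrak m_{p_0}\cdots\mathfrak m_{p_k}$ of maximal ideals, not necessarily distinct (see [BFS, B-S]). The second property implies the first, and for $k=1$ both mean very ampleness.

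When $A$ is an abelian variety and $L$ is ample, Bauer and Szemberg [BS1] proved that $L^{\otimes(k+2)}$ is $k$-jet ample. Much less is known when $L$ is not a power of another line bundle. The basic case is a general $(A,L)$ of dimension $g$ and type $(1,\ldots,1,d)$, for which $h^0(A,L)=d$. The problem is to decide how large $d$ must be. In this paper, we shall determine the order of growth of the answer in $g$, for both properties. We assume throughout that $k\ge2$.

Debarre, Hulek and Spandaw [DHS] showed that such an $L$ is base-point-free exactly when $d>g$, and is very ample when $d>2^g$. They conjectured that a linear bound suffices for very ampleness (their value $2g+2$ was ruled out by Iyer [Iye]). For $g=2$, higher order embeddings are treated in [BS2]. In arbitrary dimension, the best bound we know of, for either property, is due to Ito [Ito] and Caucci [Cau]: $L$ is $k$-jet ample if
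$$d\ \ge\ 1+(k+1)+\ldots+(k+1)^g. \tag{1.1}$$
Their method requires the basepoint-freeness threshold of [J-P] to be less than $1/(k+1)$. This threshold is at least $d^{-1/g}$, so the method cannot apply when $d\le (k+1)^g$.

Counting dimensions shows that a $k$-jet ample line bundle has at least $\binom{g+k}{k}$ independent sections. In section 4, we prove that this count is correct up to a factor depending only on $k$.

**Theorem A.** *Let $(A,L)$ be a general polarized abelian variety of type $(d_1,\ldots,d_g)$. Then $L$ is $k$-jet ample provided that*
$$d_g\ \ge\ 2^{k+1}(k+1)^4\binom{g+k}{k}.$$

In section 6, we obtain a much smaller bound for subschemes of length $k+1$. It rests on a combinatorial result proved in section 5.

**Theorem B.** *Let $(A,L)$ be a general polarized abelian variety of type $(d_1,\ldots,d_g)$. Then $L$ is $k$-very ample provided that*
$$d_g\ \ge\ (3k+3)^{3k+6}\,g.$$

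The same section contains a bound in the opposite direction.

**Theorem C.** *Let $g\ge k-1$. If a line bundle of type $(1,\ldots,1,d)$ on an abelian variety of dimension $g$ is $k$-very ample, then $d\ge (k-1)(2g-k+2)$.*

Let $V_k(g)$ be the least integer such that the general polarization of type $(1,\ldots,1,d)$ in dimension $g$ is $k$-very ample for all $d\ge V_k(g)$. Define $J_k(g)$ in the same way for $k$-jet ampleness. The three theorems and the dimension count give the following.

**Theorem D.** *For fixed $k$, the ratios $V_k(g)/g$ and $J_k(g)/g^k$ are bounded above and below by positive constants.*

Theorems A and B improve on (1.1) whenever $g\ge 15k$, while (1.1) remains better for fixed $g$ and large $k$. We have not optimized the constants, and we do not determine the exact values of $V_k(g)$ and $J_k(g)$.

We work with an abelian variety isogenous to a product of elliptic curves, as in [BLR] and in Proposition 2 of [DHS]. We take the factors to be Tate curves whose periods have rationally independent valuations. A linear form on $\mathcal O_Z$, applied to a theta series, gives a nonzero sum whenever a single term has the least valuation. In section 3, we show that this happens for one of $d_g$ theta series, unless many different exponents can give the least valuation. Sections 4 and 6 bound the number of these exponents.

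Valuations of theta series are studied in general in [FRSS]. Proving non-vanishing by isolating a term of least weight is a standard idea in polynomial identity testing (see [AGKS]).

**Conventions:** A type $(d_1,\ldots,d_g)$ satisfies $d_1|d_2|\cdots|d_g$, and we put $d=d_g$. "General" means in a nonempty Zariski open subset of the moduli space over $\mathbb C$. The standard basis of $\mathbb Z^g$ is $e_1,\ldots,e_g$, and $|n|=\sum_i|n_i|$ for $n\in\mathbb Z^g$.

## 2. Basic facts about theta functions over a valued field

This section reduces Theorems A and B to a single example, and describes that example.

Let $K=\mathbb C((\tau^{\mathbb R}))$ be the field of Hahn series. Let $v$ be its valuation, with $v(\tau^r)=r$, and let $O$ be its valuation ring. The field $K$ is complete and algebraically closed. It has the cardinality of the continuum, so it is isomorphic to $\mathbb C$ as an abstract field.

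**Lemma 2.1.** *If one polarized abelian variety of a given type over $K$ is $k$-very ample (respectively, $k$-jet ample), then so is the general complex one of that type.*

*Proof.* Both properties depend only on the polarization, since the line bundles representing it are translates of each other. The moduli space is irreducible (see Chapter 8 of [Bi-L]) and $K\cong\mathbb C$. So it suffices to check that both properties are open in a family $\mathcal A\to S$ with a relatively ample line bundle.

In the first case, take the universal subscheme over the relative Hilbert scheme of $k+1$ points. In the second case, take the subscheme over the $(k+1)$-fold fiber product of $\mathcal A$ defined by the product of the ideals of the $k+1$ tautological sections. These subschemes are finite over their parameter spaces, and the formation of $H^0$ of an ample line bundle on an abelian scheme commutes with base change. Hence surjectivity fails exactly on the support of a coherent cokernel. The parameter spaces are proper over $S$, so the image of this support in $S$ is closed. ∎

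Fix positive real numbers $P_1,\ldots,P_g$ which are linearly independent over $\mathbb Q$. For $\chi,\chi'\in\mathbb R^g$, put $\langle\chi,\chi'\rangle=\sum_iP_i\chi_i\chi'_i$. Define
$$\eta=\frac1d(1,\ldots,1),\qquad X=\mathbb Z\frac{e_1}{d_1}\oplus\ldots\oplus\mathbb Z\frac{e_{g-1}}{d_{g-1}}\oplus\mathbb Z\eta\ \subset\ \mathbb Q^g. \tag{2.2}$$
Since $e_1,\ldots,e_{g-1},d\eta$ is a basis of $\mathbb Z^g$, we have $\mathbb Z^g\subset X$ and $X/\mathbb Z^g\cong\bigoplus_i\mathbb Z/d_i$.

Let $T=\operatorname{Spec}K[X]$. Denote its characters by $x^\chi$, and put $x_i=x^{e_i}$. Define a homomorphism $\gamma\colon X\to T(K)$ by $x^\chi(\gamma(\chi'))=\tau^{\langle\chi,\chi'\rangle}$. The functions $x_1,\ldots,x_g$ exhibit
$$A=T/\gamma(\mathbb Z^g)$$
as a finite étale cover of the product of the Tate curves $\mathbb G_m/\tau^{P_i\mathbb Z}$. So $A$ is an abelian variety over $K$.

We use the following facts from uniformization theory (Theorems 6.7 and 6.13 and Proposition 5.2 of [Bo-L]; see also section 3 of [FRSS]). The transformation law
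$$\theta(\gamma(n)x)=\tau^{-\langle n,n\rangle/2}\,x^{-n}\,\theta(x),\qquad n\in\mathbb Z^g, \tag{2.3}$$
defines a line bundle $L$ on $A$, which is ample because $\langle\ ,\ \rangle$ is positive definite. Its sections are the analytic functions on $T$ satisfying (2.3). Two laws of this kind define isomorphic line bundles if and only if they differ by the factors $\tau^{\langle n,\chi\rangle}$ for some $\chi\in X$. In particular, each $\chi\in X$ gives a section
$$\theta_\chi=\sum_{\mu\in\chi+\mathbb Z^g}\tau^{\langle\mu,\mu\rangle/2}\,x^\mu\ \in\ H^0(A,L). \tag{2.4}$$

**Lemma 2.5.** *The line bundle $L$ has type $(d_1,\ldots,d_g)$.*

*Proof.* Translation by $p\in T(K)$ multiplies the factor in (2.3) by $x^{-n}(p)$. So it preserves $L$ if and only if there is $\chi\in X$ with $x^n(p)=x^n(\gamma(\chi))$ for all $n\in\mathbb Z^g$. Such points form the subgroup $\gamma(X)\times\operatorname{Hom}(X/\mathbb Z^g,K^*)$. Its quotient by $\gamma(\mathbb Z^g)$ is the kernel of the polarization, and is isomorphic to $(\bigoplus_i\mathbb Z/d_i)^2$. ∎

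## 3. Leading exponents

In this section, we reduce the surjectivity of a restriction map to a counting problem in $\mathbb Z^g$. We then locate the lattice points to be counted.

Let $Z\subset A$ be a finite subscheme, and put $B=H^0(Z,\mathcal O_Z)$. Assume that there are points $p_0,\ldots,p_k$ of $Z$, not necessarily distinct, such that
$$\mathfrak m_{p_0}\cdots\mathfrak m_{p_k}=0\quad\text{in }B. \tag{3.1}$$
This holds for the subschemes in the definition of $k$-jet ampleness. A composition series of $B$ shows that it also holds when $Z$ has length $k+1$. Every point of $Z$ occurs among the $p_j$.

The map $T\to A$ is a local isomorphism. Choosing one preimage of each point of $Z$ gives a *lift* of $Z$ to a closed subscheme of $T$, whose points we denote by the same letters. A lift trivializes $L|_Z$ and presents $B$ as a quotient of $K[X]$. The restriction of $\theta_\chi$ to $Z$ is then the sum in $B$ of the series (2.4).

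An *order function* on a $K$-vector space is a function $\nu$ with values in $\mathbb R\cup\{\infty\}$ such that $\nu(b+b')\ge\min(\nu(b),\nu(b'))$ and $\nu(cb)=v(c)+\nu(b)$ for $c\in K$.

**Definition 3.2.** Fix a lift of $Z$, an order function $\nu$ on $B$, and $\beta\in\mathbb R^g$. For $n\in\mathbb Z^g$ and $u\in[0,1]$, put
$$W_n(u)=\frac12\sum_{i=1}^gP_i(n_i+\beta_i+u)^2,\qquad f_n(u)=\nu(x^n)+W_n(u).$$
We say that $n$ is *leading at $u$* if $f_n(u)<f_{n'}(u)$ for all $n'\ne n$. Let $\mathcal L$ be the set of $n$ which are leading at some $u\in(0,1)$.

Writing $x^n$ in a fixed basis of $B$, we see that $\nu(x^n)\ge -C(1+|n|)$ for some constant $C$. So $f_n\to\infty$ uniformly on $[0,1]$ as $|n|\to\infty$. Therefore $\mathcal L$ is finite, and each of its elements is leading on an open interval.

**Proposition 3.3.** *Assume that $|\mathcal L|\le M$ for every choice of the lift, of $\nu$ and of $\beta$. If $d>(k+1)^2M$, then $H^0(A,L)\to H^0(Z,L|_Z)$ is surjective.*

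*Proof.* Put $t=x^\eta$, and put $a(p)=d\cdot v(t(p))$ for $p\in T(K)$. Replacing $p$ by $\gamma(n)p$ adds $\sum_iP_in_i$ to $a(p)$. So we can choose the lift in such a way that, for any two of its points,
$$a(p)-a(p')\in\sum_i\mathbb ZP_i\quad\Longrightarrow\quad a(p)=a(p'). \tag{3.4}$$
Write $B=\prod_aB_a$, where $B_a$ is supported at the points with $a(p)=a$. There are at most $k+1$ factors.

Let $\lambda$ be a nonzero linear form on $B$. We must find a theta function on which it does not vanish. Write $\lambda=\sum_a\lambda_a$, where $\lambda_a$ factors through $B_a$. The characters span $B$, so we can fix $\chi\in X$ such that $\lambda_a(x^\chi)\ne0$ for some $a$.

Put $t_a=\tau^{-a/d}t$. By (3.1), the product of the elements $t_a-t_a(p_j)$, over those $j$ with $a(p_j)=a$, is zero in $B_a$. This is a monic equation for $t_a$ of degree at most $k+1$. Its coefficients lie in $O$, and its constant term is a unit. Hence any $k+1$ consecutive powers of $t_a$ generate the same $O$-submodule of $B_a$ as all its powers do. It follows that
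$$\nu_a(b)=\min_{c\in\mathbb Z}\,v\big(\lambda_a(x^\chi t_a^c\,b)\big) \tag{3.5}$$
is an order function on $B$, and that the minimum is attained among any $k+1$ consecutive values of $c$.

Take $\beta=\chi$, and define $F_{a,n}(u)=au+\nu_a(x^n)+W_n(u)$. For an integer $c$ with $0<c<d$, we have
$$\lambda(\theta_{\chi+c\eta})=\sum_{a,n}\tau^{\,ac/d+W_n(c/d)}\,\lambda_a(x^\chi t_a^c\,x^n). \tag{3.6}$$
The term indexed by $(a,n)$ has valuation at least $F_{a,n}(c/d)$.

At least one $F_{a,n}$ is finite, and only finitely many of these functions attain the minimum somewhere on $[0,1]$. The difference of two finite ones is an affine function of slope
$$a-a'+\sum_iP_i(n_i-n'_i).$$
By (3.4) and the independence of the $P_i$, this slope is nonzero unless $(a,n)=(a',n')$. So outside a finite subset of $(0,1)$, the minimum is attained by exactly one pair $(a,n)$. The set where a given pair is the only minimum is an open interval, and on it $n$ is leading for $\nu_a$. There are at most $(k+1)M$ such intervals.

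Since $d>(k+1)^2M$, one of these intervals has length greater than $(k+1)/d$. Let $(a,n)$ be its pair. The interval contains $c/d$ for $k+1$ consecutive integers $c$, and one of them attains the minimum in (3.5) for $b=x^n$. For this $c$, the term of (3.6) indexed by $(a,n)$ has valuation exactly $F_{a,n}(c/d)$, and every other term has larger valuation. Thus $\lambda(\theta_{\chi+c\eta})\ne0$. ∎

From now on, fix a lift, $\nu$ and $\beta$ with $\mathcal L\neq\emptyset$. Put $f(u)=\min_nf_n(u)$. For $0\le j\le k$ and $1\le i\le g$, define
$$\zeta_{j,i}(u)=-\frac{v(x_i(p_j))}{P_i}-\beta_i-u. \tag{3.7}$$
Call $u\in(0,1)$ a *wall* of $p_j$ if $\zeta_{j,i}(u)\in\frac12+\mathbb Z$ for some $i$. Away from these walls, let $z_j(u)\in\mathbb Z^g$ be the lattice point nearest to $(\zeta_{j,i}(u))_i$.

As $u$ increases, each coordinate of $z_j(u)$ changes at most once, and it then drops by $1$. So $p_j$ has at most $g$ walls, and $z_j(u)$ takes at most $g+1$ values. For each $n\in\mathcal L$, we fix $u_n\in(0,1)$ such that $n$ is leading at $u_n$ and $u_n$ is not a wall of any $p_j$.

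Suppose that $u$ is not a wall of any $p_j$, and let $n\in\mathbb Z^g$. Let $\Sigma_j(n)$ be the set of pairs $(i,h)$ where $h$ is a nonzero integer between $0$ and the $i$-th coordinate of $z_j(u)-n$, inclusive. This set has $|z_j(u)-n|$ elements, and together with $n$ it determines $z_j(u)$.

**Lemma 3.8.** *Let $J\subset\{0,\ldots,k\}$. Let $(i_j,h_j)\in\Sigma_j(n)$, for $j\in J$, be distinct pairs, and let $\epsilon_j$ be the sign of $h_j$. Put*
$$\Xi=x^n\prod_{j\in J}\Big(1-\big(x_{i_j}/x_{i_j}(p_j)\big)^{\epsilon_j}\Big)\ \in\ B.$$
*Then $\nu(\Xi)+W_n(u)\ge f(u)$, with equality if and only if $f_n(u)=f(u)$.*

*Proof.* It suffices to show that $\nu(\Xi-x^n)+W_n(u)>f(u)$. The difference $\Xi-x^n$ is a sum, over the nonempty subsets $S\subset J$, of terms
$$b_S=\pm\, x^{n+\sigma}\prod_{j\in S}x_{i_j}(p_j)^{-\epsilon_j},\qquad \sigma=\sum_{j\in S}\epsilon_je_{i_j}.$$
From the definition of $W_n$, we get
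$$W_{n+\sigma}(u)-W_n(u)=\sum_iP_i\Big(\sigma_i(n_i+\beta_i+u)+\frac{\sigma_i^2}{2}\Big). \tag{3.9}$$
Combining this with (3.7) yields $\nu(b_S)+W_n(u)=f_{n+\sigma}(u)+\Delta$, where
$$\Delta=\sum_iP_i\Bigg(\sum_{j\in S,\ i_j=i}\epsilon_j\big(\zeta_{j,i}(u)-n_i\big)-\frac{\sigma_i^2}{2}\Bigg).$$

Fix an index $i$ which occurs as $i_j$ for some $j\in S$. Suppose that $r$ of the corresponding $h_j$ are positive and $s$ are negative, so that $\sigma_i=r-s$. For each of them, $\epsilon_j(\zeta_{j,i}(u)-n_i)>|h_j|-\frac12$. These $h_j$ are distinct, so the inner sum is greater than $(r^2+s^2)/2\ge\sigma_i^2/2$. Hence $\Delta>0$, and $\nu(b_S)+W_n(u)>f(u)$ for every $S$. ∎

**Proposition 3.10.** *Let $n\in\mathcal L$ and $u=u_n$. Then one of the following holds:*

(i) *$|n-z_j(u)|\le k-1$ for some $j$;*

(ii) *$z_0(u)=\ldots=z_k(u)$ and $|n-z_0(u)|=k$.*

*Proof.* Assume that (i) fails. Then each of the $k+1$ sets $\Sigma_j(n)$ has at least $k$ elements. Suppose that their union has at least $k+1$ elements. By Hall's marriage theorem, they have distinct representatives. Apply Lemma 3.8 with $J=\{0,\ldots,k\}$. Since $f_n(u)=f(u)$, the number $\nu(\Xi)$ is finite. But the $j$-th factor of $\Xi$ lies in $\mathfrak m_{p_j}$, so $\Xi=0$ by (3.1). This contradiction shows that the sets $\Sigma_j(n)$ coincide and have $k$ elements, which is (ii). ∎

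## 4. The bound for $k$-jet ampleness

Proposition 3.10 already shows that $|\mathcal L|$ is at most of order $g^{k+1}$. In this section, we shall remove one factor of $g$. We begin with a lemma on lower envelopes, whose proof is the standard one from the theory of Davenport–Schinzel sequences (see [H-S]).

Divide an interval into $R$ open *cells*. A *segment* is an affine function defined on an open interval whose ends are ends of cells. Given a finite family of segments, call a pair (segment, cell) *visible* if, at some point of the cell, the segment is defined and is strictly smaller than all other segments defined there.

**Lemma 4.1.** *A family of $N$ segments has at most $4N+R\lceil\log_2R\rceil$ visible pairs.*

*Proof.* First assume that all the segments have the same left end. Choose a point witnessing each visible pair, and list the corresponding segments from left to right. Equal neighbours in this list come from different cells. So merging equal neighbours removes at most $R-1$ entries.

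The resulting word has no subsequence $s,s',s,s'$ with $s\ne s'$. Indeed, both segments would be defined at the first three of these points, and the affine function $s-s'$ would change sign twice. In such a word, the letter whose first occurrence comes last occurs only once. Deleting it, and merging its neighbours if they are equal, shows by induction that the word has length at most $2N$. So there are at most $2N+R$ visible pairs. The same holds when all the segments have the same right end.

In general, we use induction on $R$, the case $R=1$ being clear. Split the cells into the first $\lfloor R/2\rfloor$ and the last $\lceil R/2\rceil$. Let $N^*$ segments contain the splitting point in their domains. A visible pair stays visible when other segments are deleted. So by the first case, applied on each side, these $N^*$ segments account for at most $4N^*+R$ visible pairs. Every other segment lies on one side. By induction, they account for at most $4(N-N^*)+R(\lceil\log_2R\rceil-1)$ visible pairs. ∎

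**Proposition 4.2.** *For every $Z$ satisfying (3.1), we have $|\mathcal L|<2^{k+1}(k+1)^2\binom{g+k}{k}$.*

*Proof.* Put $Q=\binom{g+k}{k}$. The number of $\sigma\in\mathbb Z^g$ with $|\sigma|\le r$ is at most $2^r\binom{g+r}{r}$. So the number of $n\in\mathcal L$ satisfying Proposition 3.10 (i) is at most
$$(k+1)(g+1)\,2^{k-1}\binom{g+k-1}{k-1}\ \le\ 2^{k-1}k(k+1)\,Q. \tag{4.3}$$

Next we count those satisfying (ii). For each $\sigma$ with $|\sigma|=k$, fix an expression $\sigma=\sum_{j=1}^k\delta_je_{i_j}$ with $\delta_j=\pm1$, and put
$$D_\sigma=\prod_{j=1}^k\big(x_{i_j}^{\delta_j}-x_{i_j}(p_j)^{\delta_j}\big)\ \in\ \mathfrak m_{p_1}\cdots\mathfrak m_{p_k}.$$
By (3.1), $\mathfrak m_{p_0}$ annihilates $D_\sigma$. For $u$ not a wall of $p_0$, define
$$H_\sigma(u)=\nu(D_\sigma)+W_{z_0(u)+\sigma}(u)-W_{z_0(u)}(u).$$

**Claim.** *Let $n\in\mathcal L$ satisfy (ii), and put $u=u_n$ and $z=z_0(u)$. Then $H_{n-z}(u)<H_\sigma(u)$ for every $\sigma\ne n-z$ with $|\sigma|=k$.*

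*Proof.* Let $|\sigma|=k$. The sets $\Sigma_j(z+\sigma)$ all coincide, and their $k$ elements can be listed as $(i_j,h_j)$, $1\le j\le k$, with $h_j$ of sign $-\delta_j$. For the exponent $z+\sigma$, the element of Lemma 3.8 is then
$$\Xi=x^zD_\sigma=x^z(p_0)\,D_\sigma.$$
So $v(x^z(p_0))+W_z(u)+H_\sigma(u)\ge f(u)$, with equality if and only if $z+\sigma=n$. ∎

The walls of $p_0$ divide $(0,1)$ into $R\le g+1$ cells. By (3.9), $H_\sigma$ involves only the coordinates of $z_0(u)$ in the support of $\sigma$. So each finite $H_\sigma$ consists of at most $k+1$ segments. This gives at most $(k+1)2^kQ$ segments in all.

By the Claim, each $n$ satisfying (ii) gives a visible pair. The pair determines $n$, since the cell determines $z$ and the segment determines $n-z$. As $k\ge2$, we have $R\lceil\log_2R\rceil\le g(g+1)<2Q$. Now Lemma 4.1 and (4.3) give
$$|\mathcal L|\ \le\ 2^kQ\Big(\frac{k(k+1)}2+4(k+1)+\frac12\Big)\ <\ 2^{k+1}(k+1)^2Q.\qquad∎$$

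**Theorem 4.4.** *If $d_g\ge2^{k+1}(k+1)^4\binom{g+k}{k}$, then a general polarized abelian variety of type $(d_1,\ldots,d_g)$ is $k$-jet ample.*

*Proof.* By Proposition 4.2 and Proposition 3.3, the line bundle of section 2 is $k$-jet ample. Now apply Lemma 2.5 and Lemma 2.1. ∎

## 5. Bases of least cost

When $B$ has dimension $k+1$, few of the $g$ variables can matter at a given $u$. Here we bound how often the relevant variables change as $u$ moves. The setting is that of valuated matroids [D-W], with weights depending on a parameter as in [Epp]. We need to follow all the initial parts of a sequence of vectors at once.

Let $V$ be a $K$-vector space of dimension $m\ge2$. Let $w_1,\ldots,w_G\in V$, and let $\omega_1,\ldots,\omega_G$ be affine functions on $\mathbb R$, called *weights*. For $j\le l\le G$, we say that $j$ is *exposed at $(l,u)$* if there is an order function $\nu$ on $V$ such that $\nu(w_j)$ is finite and
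$$\nu(w_j)+\omega_j(u)<\nu(w_i)+\omega_i(u)\qquad\text{for all } i\le l,\ i\ne j. \tag{5.1}$$

**Proposition 5.2.** *Let $U\subset\mathbb R$ be finite. Then $U$ can be cut at no more than $(3m^2)^mG$ places so that the following holds. For each piece $U'$ and each $l$, at most $m$ indices are exposed at $(l,u)$ for some $u\in U'$.*

Before proving this, we put the data in general position. For each of the finitely many triples $(j,l,u)$ with $u\in U$ and $j$ exposed at $(l,u)$, fix an order function as in (5.1). Add a basis $w_{1-m},\ldots,w_0$ of $V$ at the beginning of the sequence, with constant weights so large that (5.1) still holds.

Call a set $I$ of indices a *basis* if $(w_i)_{i\in I}$ is a basis of $V$. Its *cost* is the affine function
$$v\big(\det(w_i)_{i\in I}\big)+\sum_{i\in I}\omega_i(u),$$
where determinants are taken in fixed coordinates. Perturb the weights slightly, keeping the chosen inequalities (5.1). We may then assume that distinct sets of indices have distinct total slopes, and that distinct bases have distinct costs at each point of $U$.

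Call $u$ *critical* if two bases have the same cost at $u$. There are finitely many critical values, and none lies in $U$. If $u$ is not critical and $J$ contains a basis, let $I(J,u)$ be the basis of least cost contained in $J$.

**Lemma 5.3.** *Let $J$ contain a basis, and put $\Lambda_J(u)=\sum_{i\in J}O\,\tau^{\omega_i(u)}w_i$.*

(i) *A basis $I\subset J$ has least cost at $u$ among the bases in $J$ if and only if $\Lambda_I(u)=\Lambda_J(u)$;*

(ii) *$I(J\cup\{j\},u)\subset I(J,u)\cup\{j\}$ for non-critical $u$;*

(iii) *as $u$ increases, a fixed index enters or leaves $I(J,u)$ at most $2m$ times.*

*Proof.* (i) If $I$ has least cost, then Cramer's rule shows that each generator of $\Lambda_J(u)$ lies in $\Lambda_I(u)$. Conversely, if $\Lambda_I(u)=\Lambda_J(u)$, then the transition matrix to any other basis in $J$ has entries in $O$. So that basis does not have smaller cost.

(ii) By (i), the sets $I(J,u)\cup\{j\}$ and $J\cup\{j\}$ generate the same module. So the basis of least cost in the first set also generates it, and has least cost in the second set.

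(iii) Let $u_0$ be critical. By (i) and Nakayama's lemma, the bases in $J$ of least cost at $u_0$ are the sets which reduce to bases of $\Lambda_J(u_0)\otimes_O\mathbb C$. Just after $u_0$, the basis $I(J,u)$ is the one among them with the least total slope. It is produced by the greedy algorithm. So for each $r$, its $r$-th smallest slope is at most the $r$-th smallest slope of any of the others. One of these is the basis $I(J,u)$ just before $u_0$.

Thus the $r$-th smallest slope in $I(J,u)$ never increases with $u$. The slopes are distinct, so a fixed index has the $r$-th smallest slope during at most one interval. There are $m$ values of $r$. ∎

*Proof of Proposition 5.2.* Put $I_l(u)=I(\{1-m,\ldots,l\},u)$. By Lemma 5.3 (i) and (5.1), an index exposed at $(l,u)$ with $u\in U$ belongs to $I_l(u)$. So it suffices to bound the number of critical values at which some $I_l$ changes.

For $j\ge1$, list $I_{j-1}(u)\cup\{j\}$ as $j=b_0>b_1>\ldots>b_m$. By Lemma 5.3 (ii), $I_j(u)$ is obtained by deleting one entry. Let $\pi_j(u)\in\{0,\ldots,m\}$ be its position. The functions $\pi_j$ determine all the $I_l$.

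Let $N_r$ be the sum over $j$ of the numbers of jumps of the functions $\min(\pi_j,r)$. Then $N_0=0$, and we must show that $N_m\le(3m^2)^mG$.

Fix $r<m$. Put $s_j(u)=(b_0,\ldots,b_r)$ if $\pi_j(u)\ge r$, and put $s_j(u)=*$ otherwise.

**Claim.** *The functions $s_1,\ldots,s_G$ have at most $(r+1)N_r$ jumps in total.*

*Proof.* The $s_j$ can be computed from the word whose $j$-th letter is $\min(\pi_j,r)$, by keeping track of the $r$ largest elements of $I_j$. Start with the list $(0,-1,\ldots,1-r)$. At step $j$, put $j$ in front of the list, and then delete the entry whose position, counted from $0$, is the $j$-th letter. If this letter is $r$, then $s_j$ is the list just before the deletion. Otherwise $s_j=*$.

This procedure makes sense for every word in $\{0,\ldots,r\}^G$. Compare two words which differ only in the $j$-th letter. Suppose that before some later step, the two lists agree in their first $q$ entries. Then they still do so after that step. If $q<r$ and the letter is $r$, they even agree in their first $q+1$ entries. So after $r$ later occurrences of the letter $r$, the lists are equal.

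Hence changing one letter changes at most $r+1$ of $s_1,\ldots,s_G$. At each critical value, we may change the letters one at a time. ∎

By the Claim, the functions $s_j$ have at most $G+(r+1)N_r$ maximal intervals of constancy in total. On an interval where $s_j=*$, we have $\min(\pi_j,r+1)=\min(\pi_j,r)$. On an interval where $s_j=(b_0,\ldots,b_r)$, consider the fixed set
$$J=\{i\mid i\le b_r\}\cup\{b_0,\ldots,b_{r-1}\}.$$
It contains $I_j(u)$ and is contained in $\{1-m,\ldots,j\}$. So $I_j(u)=I(J,u)$. Moreover, $\pi_j(u)=r$ if and only if $b_r\notin I(J,u)$. By Lemma 5.3 (iii), $\min(\pi_j,r+1)$ has at most $2m$ jumps inside the interval.

Adding the possible jumps at the ends of the intervals, we obtain
$$N_{r+1}\ \le\ N_r+(r+1)N_r+2m\big(G+(r+1)N_r\big).$$
Since $r+1\le m$ and $m\ge2$, this gives $N_{r+1}+G\le3m^2(N_r+G)$. Therefore $N_m\le(3m^2)^mG$. ∎

## 6. The bounds for $k$-very ampleness

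We now return to the notation of section 3 and prove Theorems B and C. The random colouring in the next proof is the device of [AYZ].

**Proposition 6.1.** *Let $Z$ have length $m=k+1$. Then $|\mathcal L|\le4\cdot3^{3m-2}m^{3m+1}g$.*

*Proof.* By Proposition 3.10, $\mathcal L$ is the union of the $m$ sets
$$\mathcal L_j=\{\,n\in\mathcal L\ :\ |n-z_j(u_n)|\le k\,\}.$$
Fix $j$, and write $z(u)=z_j(u)$.

Colour the indices $1,\ldots,g$ independently and uniformly with $k$ colours. Call $n\in\mathcal L_j$ *colourful* if the indices in the support of $n-z(u_n)$ have distinct colours. There are at most $k$ such indices, so this has probability at least $k!/k^k\ge3^{-k}$. Fix a colouring for which at least $3^{-k}|\mathcal L_j|$ elements are colourful.

Let $\rho_i$ be the wall at which the $i$-th coordinate of $z(u)$ changes, and put $\rho_i=1$ if there is none. Denote this coordinate by $z_i^-$ for $u<\rho_i$, and put $z_i^+=z_i^--1$. For $1\le i\le g$, $0<|h|\le k$ and each sign $\pm$, take the vector $x_i^h\in B$ with the weight
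$$\omega^\pm_{i,h}(u)=P_i\Big(h(z_i^\pm+\beta_i+u)+\frac{h^2}{2}\Big). \tag{6.2}$$
Call it *active* at $u$ if the sign is $-$ and $u<\rho_i$, or if the sign is $+$ and $u>\rho_i$.

Sort these $4kg$ weighted vectors into $2k$ sequences, according to the colour of $i$ and the sign. Order the sequences with sign $+$ by increasing $\rho_i$, and those with sign $-$ by decreasing $\rho_i$. Then at each $u$, the active vectors form an initial part of each sequence.

Let $n$ be colourful, and put $u=u_n$ and $\sigma=n-z(u)$. Let $\sigma_i\ne0$. We claim that the active vector $x_i^{\sigma_i}$ is exposed at $u$ in the active part of its sequence. Define the order function
$$\nu'(b)=\nu(x^{n-\sigma_ie_i}\,b).$$
Let $x_{i'}^{h}$ be another active member of that sequence, and put $n'=n-\sigma_ie_i+he_{i'}$. Then $n'\ne n$. Since $i'$ has the colour of $i$, it is not in the support of $\sigma-\sigma_ie_i$. So (3.9) and (6.2) give
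$$\big(\nu'(x_{i'}^h)+\omega^\pm_{i',h}(u)\big)-\big(\nu'(x_i^{\sigma_i})+\omega^\pm_{i,\sigma_i}(u)\big)=f_{n'}(u)-f_n(u)>0.$$
This proves the claim.

Apply Proposition 5.2 to each of the $2k$ sequences, with $V=B$ and $U=\{u_n\mid n\in\mathcal L\}$. Cut $U$ at all the resulting places, and also at the walls of $p_j$. The number of pieces is at most
$$1+g+4kg(3m^2)^m\ \le\ 4mg(3m^2)^m.$$

On one piece, $z(u)$ and the active parts are constant. For a colourful $n$ with $u_n$ in this piece, each colour contributes to $n-z(u_n)$ either nothing, or the exponent of one of at most $2m$ exposed vectors. So there are at most $(2m+1)^k\le(3m)^k$ such $n$. Summing over the pieces and over $j$, we get
$$|\mathcal L|\ \le\ m\cdot3^k\cdot4mg(3m^2)^m\cdot(3m)^k\ =\ 4\cdot3^{3m-2}m^{3m+1}g.\qquad∎$$

**Theorem 6.3.** *If $d_g\ge(3k+3)^{3k+6}g$, then a general polarized abelian variety of type $(d_1,\ldots,d_g)$ is $k$-very ample.*

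*Proof.* With $m=k+1$, we have
$$m^2\cdot4\cdot3^{3m-2}m^{3m+1}g<(3m)^{3m+3}g\le d.$$
By Proposition 6.1 and Proposition 3.3, the line bundle of section 2 is $k$-very ample. Now apply Lemma 2.5 and Lemma 2.1. ∎

Finally, we prove the lower bound. Here $A$ is an arbitrary complex abelian variety of dimension $g$.

**Theorem 6.4.** *Let $g\ge k-1$, and let $L$ be a $k$-very ample line bundle of type $(1,\ldots,1,d)$ on $A$. Then $d\ge(k-1)(2g-k+2)$.*

*Proof.* After a translation, $L$ is symmetric. Lift the involution $-1$ to $L$ so that it acts trivially on the fiber at the origin. For type $(1,\ldots,1,d)$, the space of even sections has dimension at most $d/2+1$ (see section 4.6 of [Bi-L]). Odd sections vanish at the origin and $L$ is globally generated, so there is an even section $s_0$ with $s_0(0)\ne0$.

Let $D\in\operatorname{Sym}^2T_0A$, viewed as a second order differential operator with constant coefficients. The equation $D(s/s_0)(0)=0$ holds automatically for $s=s_0$ and for odd $s$. So requiring it for all $s\in H^0(A,L)$ imposes at most $d/2$ linear conditions on $D$.

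The tensors of rank at most $k-1$ form a cone of dimension $(k-1)(2g-k+2)/2$. Suppose that $d<(k-1)(2g-k+2)$. Then this cone contains a nonzero solution. In suitable linear coordinates, it is $D=\partial_1^2+\ldots+\partial_r^2$ with $1\le r\le k-1$.

Consider the germs $\varphi$ at the origin such that $\varphi,\partial_1\varphi,\ldots,\partial_r\varphi$ and $D\varphi$ all vanish at $0$. By the Leibniz rule, they form an ideal. It defines a subscheme $Z$ of length $r+2\le k+1$. The nonzero linear form $\varphi\mapsto D\varphi(0)$ on $\mathcal O_Z$ vanishes on every $s/s_0$. So the restriction to $Z$ is not surjective, which contradicts $k$-very ampleness. ∎

**Remark 6.5.** By the Main Theorem of [C-G], a $k$-very ample line bundle $L$ embeds the Hilbert scheme $A^{[k]}$ into the Grassmannian of $k$-dimensional quotients of $H^0(A,L)$. Take $A$ general of type $(1,\ldots,1,d)$ with $d=(3k+3)^{3k+6}g$. Theorem 6.3 then embeds $A^{[k]}$, including its non-smoothable components, into a Grassmannian whose dimension $k(d-k)$ is linear in $g$.

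## References

[AGKS] M. Agrawal, R. Gurjar, A. Korwar, N. Saxena, *Hitting-sets for ROABP and sum of set-multilinear circuits*, SIAM J. Comput. **44** (2015), 669–697.

[AYZ] N. Alon, R. Yuster, U. Zwick, *Color-coding*, J. ACM **42** (1995), 844–856.

[BS1] Th. Bauer, T. Szemberg, *Higher order embeddings of abelian varieties*, Math. Z. **224** (1997), 449–455.

[BS2] Th. Bauer, T. Szemberg, *Primitive higher order embeddings of abelian surfaces*, Trans. Amer. Math. Soc. **349** (1997), 1675–1683.

[BFS] M. Beltrametti, P. Francia, A. J. Sommese, *On Reider's method and higher order embeddings*, Duke Math. J. **58** (1989), 425–439.

[B-S] M. Beltrametti, A. J. Sommese, *On $k$-jet ampleness*, in: Complex Analysis and Geometry, Plenum, 1993, 355–376.

[Bi-L] Ch. Birkenhake, H. Lange, *Complex Abelian Varieties*, second edition, Springer, 2004.

[BLR] Ch. Birkenhake, H. Lange, S. Ramanan, *Primitive line bundles on abelian threefolds*, Manuscripta Math. **81** (1993), 299–310.

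[Bo-L] S. Bosch, W. Lütkebohmert, *Degenerating abelian varieties*, Topology **30** (1991), 653–698.

[C-G] F. Catanese, L. Göttsche, *$d$-very-ample line bundles and embeddings of Hilbert schemes of $0$-cycles*, Manuscripta Math. **68** (1990), 337–341.

[Cau] F. Caucci, *Higher order embeddings via the basepoint-freeness threshold*, arXiv:2404.03942.

[DHS] O. Debarre, K. Hulek, J. Spandaw, *Very ample linear systems on abelian varieties*, Math. Ann. **300** (1994), 181–202.

[D-W] A. Dress, W. Wenzel, *Valuated matroids*, Adv. Math. **93** (1992), 214–250.

[Epp] D. Eppstein, *Geometric lower bounds for parametric matroid optimization*, Discrete Comput. Geom. **20** (1998), 463–476.

[FRSS] T. Foster, J. Rabinoff, F. Shokrieh, A. Soto, *Non-Archimedean and tropical theta functions*, arXiv:1705.08212.

[H-S] S. Hart, M. Sharir, *Nonlinearity of Davenport–Schinzel sequences and of generalized path compression schemes*, Combinatorica **6** (1986), 151–177.

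[Ito] A. Ito, *Higher syzygies on general polarized abelian varieties of type $(1,\ldots,1,d)$*, arXiv:2011.09687.

[Iye] J. N. Iyer, *Abelian varieties into $2g+1$-dim. linear systems*, arXiv:math/0004110.

[J-P] Z. Jiang, G. Pareschi, *Cohomological rank functions on abelian varieties*, Ann. Sci. Éc. Norm. Supér. **53** (2020), 815–846.
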